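\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TSPN}{\mathsf{TSPN}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Diam}{\mathsf{Diam}}
\newcommand{\Pen}{\mathsf{Pen}}
\newcommand{\vc}{\mathsf{vc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{A PTAS for the Traveling Salesman Problem\\ with Arbitrary Disk Neighborhoods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time approximation scheme (PTAS) for finding a shortest tour that visits $n$ disks in the plane, with no restriction on their radii or overlaps. The best previous guarantee was a constant factor [Dumitrescu and T\'oth, 2017]. Approximation schemes needed a restriction on the overlap or on the radii, as in the PTAS for unit disks of [SODA 2025: Bandyapadhyay et al.]. We build on the adaptive cells introduced for Steiner forest in [FOCS 2016: Chan, Hu and Jiang]. There are two main contributions.

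(1) We show that, after short spikes are added to a tour, $O(\frac{\log n}{\eps})$ bits suffice to describe the disks that it serves across a cut. The description uses cells whose lengths and precisions are both adapted to the tour.

(2) For arbitrary balls in any fixed dimension, we give a quasi-polynomial-time approximation scheme. We also show that in some fixed dimension there is no PTAS, unless \textbf{NP} has subexponential-time algorithms.
\end{abstract}

\section{Introduction}

We study the Traveling Salesman Problem with Neighborhoods ($\TSPN$) when the neighborhoods are Euclidean balls. The input consists of $n$ closed balls $D_1,\dots,D_n$ in $\R^d$, called disks when $d=2$. A \emph{tour} is a closed curve that meets every $D_i$, and we want a tour of minimum length. The balls may have any radii and may intersect in any way.

\subsection{Problem Background}

Arkin and Hassin~\cite{AH94} introduced $\TSPN$ in 1994, with disks as the motivating example: the radius of a disk is the distance that a buyer will travel to meet the salesman. In operations research this case is called the close-enough TSP. If all radii are zero, it is the Euclidean TSP, which is \textbf{NP}-hard and has a PTAS by Arora~\cite{Aro98} and Mitchell~\cite{Mit99}.

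\head{Neighborhoods with Limited Overlap.}
Approximation schemes were first found for disjoint fat regions of similar size~\cite{DM03,BFG09}, and then for disjoint fat regions of any size in the plane~\cite{Mit07}. For fat, weakly disjoint regions in doubling metrics, Chan and Elbassioni~\cite{CE11} gave a quasi-polynomial-time approximation scheme (QPTAS), which Chan and Jiang~\cite{CJ16} improved to a PTAS. These results rely on packing arguments, which fail when the overlap is unbounded.

\head{Overlapping Disks and Balls.}
For unit disks, constant-factor algorithms~\cite{AH94,DM03,DT16} were followed by the recent PTAS of Bandyapadhyay, Clinch, Lochet, Lokshtanov, Saurabh and Xue~\cite{BCL25}. For arbitrary disks, even a constant factor took two decades. Dumitrescu and T\'oth~\cite{DT17} obtained one by a reduction to weighted hitting set that itself loses a constant factor. To our knowledge this is still the best result, and neither a QPTAS nor \textbf{APX}-hardness was known. In fixed dimension $d\ge3$, a constant factor is known for congruent balls~\cite{DT16}.

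\head{Other Neighborhoods.}
In general $\TSPN$ is \textbf{APX}-hard~\cite{BGK05}, even for planar segments of nearly equal length~\cite{EFS09} and for lines in $\R^3$~\cite{AKLV22}. There are PTAS's for hyperplanes~\cite{AFHS19} and for parallel segments of similar length~\cite{GS25}.

\subsection{Our Contribution and Techniques}

Our main result settles the approximability of the planar problem.

\begin{theorem}[PTAS for Arbitrary Disks]\label{thm:main}
For every $0<\eps<1$, a $(1+\eps)$-approximate tour for any $n$ disks in the plane can be computed deterministically in time $(n/\eps)^{O(1/\eps)}$.
\end{theorem}

In higher dimensions, quasi-polynomial time still suffices, but polynomial time is unlikely to.

\begin{theorem}[QPTAS for Arbitrary Balls]\label{thm:qptas}
For every fixed $d\geq2$ and every $0<\eps<1$, a $(1+\eps)$-approximate tour for any $n$ balls in $\R^d$ can be computed deterministically in time $\exp\big((\frac{\log n}{\eps})^{O(d^2)}\big)$.
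\end{theorem}

\begin{theorem}[No PTAS in Some Fixed Dimension]\label{thm:hard}
Unless $\mathbf{NP}\subseteq\bigcap_{\delta>0}\mathbf{DTIME}(2^{n^\delta})$, there are constants $d$ and $\eps_0>0$ such that $\TSPN$ for balls in $\R^d$ has no polynomial-time $(1+\eps_0)$-approximation.
\end{theorem}

We do not determine the first dimension in which a PTAS fails to exist. In particular, the case $d=3$ remains open.

\head{Summary of Framework.}
As in the conference version of Arora's scheme~\cite{Aro98}, we cut rectangles recursively in their middle thirds, and we let the tour cross each cut only at portals. There are $\Theta(\log n)$ levels. Hence we may lengthen the tour by a fraction of about $\frac{\eps}{\log n}$ per level, and a subproblem may carry $O(\frac{\log n}{\eps})$ bits. We must meet both limits at once.

\head{Challenge 1: Any number of disks may cross a cut.}
Each of them can be served from either side, and we cannot enumerate these choices.

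\head{Our Solution: Guards and Spikes.}
Suppose a disk is served from the side of the cut that does not contain its center. Then it contains a disk that is centered on the cut and still meets the tour. So it is enough to record the distance to the tour along the cut, much as in the $k$-median scheme of Arora, Raghavan and Rao~\cite{ARR98}. We record an underestimate of this distance, in the form of new disks called \emph{guards}, and we require the tour to visit them.

Consider a piece of the cut that has length $t$ and lies at distance about $t$ from the tour. The squared distance is a concave function plus a fixed quadratic. Hence $O(K)$ bits give the distance with error $t/K^2$, by the entropy bounds of Dudley~\cite{Dud74} and Bronshtein~\cite{Bro76}. We show that $O(K)$ \emph{spikes} of length $O(t/K^2)$ make up for this error, at total cost $O(t/K)$. Short prongs were used for a related purpose, in the analysis of the maximum distance problem, by Alvarado, Krishnamoorthy and Vixie~\cite{AKV20}.

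\head{Challenge 2: The tour approaches a cut at many scales.}
Resolving the whole cut at the finest precision needed anywhere takes $\operatorname{polylog}(n)$ bits, which gives only a QPTAS. Chan, Hu and Jiang~\cite{CHJ16} met the same obstacle for Steiner forest, where the uniform cells of Borradaile, Klein and Mathieu~\cite{BKM08} are too numerous in doubling metrics. They let the unknown solution determine the sizes of the cells. They paid to make each cell behave as a unit, bounded the number of cells by sparsity~\cite{BGK12}, and had the dynamic program guess the cells.

\head{Our Solution: Adaptive Cells with Adaptive Precision.}
We follow this outline with a different choice of cells. The size of a cell in~\cite{CHJ16} follows the weight of a component. The length of our cells follows the distance to the tour, as in a Whitney decomposition or the stratified grid used in~\cite{DT17}. A maximal inequality gives a \emph{sparse} cut, which has few cells of every length simultaneously. We then give each cell a number of bits proportional to the square root of its length. This makes the sum over scales geometric, so that both limits are met. Trading precision against sparsity is also the theme of the patching method of Kisfaludi-Bak, Nederlof and W\k{e}grzycki~\cite{KNW25}.

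\head{Further Techniques: Forgetting Distant Cuts.}
A rectangle has $\Theta(\log n)$ ancestors, and it cannot remember the guards of all of them. We treat guards exactly like input disks, so that later guards can take over from earlier ones. Then only $O(1)$ nearby cuts matter to any rectangle.

\section{Preliminaries}

We write $B(c,r)$ for the closed ball with center $c$ and radius $r$. A \emph{geometric graph} is a multigraph whose vertices are placed at points, not necessarily distinct, and whose edges are segments. We also use the name of a graph for the set of points that it occupies. The length of a curve or graph $H$, counted with multiplicity, is $w(H)$, and $\OPT$ is the length of an optimal tour.

The algorithms are stated in the real RAM model, and hidden constant factors may depend on $d$. By repeating balls, we may assume that $n$ exceeds any given constant. We prove ratio $1+O(\eps)$, which suffices after dividing $\eps$ by a constant.

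\begin{fact}[Nearest Points]\label{fact:near}
Let $p$ and $p'$ be points of a compact set $S$ that are nearest to $c$ and $c'$, respectively. Then $0\le|c-p'|^2-|c-p|^2\le2\ip{c-c'}{p-p'}$.
\end{fact}

Indeed, the middle term equals $2\ip{c-c'}{p-p'}+|c'-p'|^2-|c'-p|^2$.

\begin{fact}[Representative Partitions~\cite{BCKN15}]\label{fact:rank}
Let $\mathcal A$ be a family of weighted partitions of a nonempty set $U$. In time polynomial in $|\mathcal A|$ and $2^{|U|}$, one can find $\mathcal A'\subseteq\mathcal A$ with $|\mathcal A'|\le2^{|U|}$ and the following property. If $\pi\in\mathcal A$ and a partition $\pi^\circ$ of $U$ have join $\{U\}$, then some $\pi'\in\mathcal A'$ of no larger weight also has join $\{U\}$ with $\pi^\circ$.
\end{fact}

\head{Rescaling Instance.}
Large balls make it unclear where an optimal tour lies, so we first locate one. Let $\Delta$ be the least power of two that is at least $(n/\eps)^{6d}$.

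\begin{lemma}[Locating a Tour]\label{lem:rescale}
In time $(n/\eps)^{O(1)}$, we can either find a point common to all the balls, or list rescaled and translated copies of the instance, one of which has the following properties. First, $\OPT\ge\Delta/40$. Second, there is a polygonal tour $\Gamma\subseteq[-\frac\Delta4,\frac\Delta4]^d$ through the origin with $w(\Gamma)\le(1+8\eps)\OPT$.
\end{lemma}
\begin{proof}
The function $f(x):=\max_i\dist(x,D_i)$ is convex. Let $\rho$ be its minimum. If $\rho=0$, we are done. Otherwise $2\rho\le\OPT\le2n\rho$, so by trying $O(\log n)$ values we obtain $t$ with $\OPT\le t\le2\OPT$. The convex body $Y:=\{x:f(x)\le t\}$ contains an optimal polygonal tour $\Gamma^*$. Let $Y_0$ be a simplex of maximum volume in $Y$. Both $\rho$ and $Y_0$ are solutions of semialgebraic problems with constant degree and a constant number of variables, so they can be found in polynomial time~\cite{BPR06}.

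In the affine coordinates in which $Y_0$ has vertices $0,e_1,\dots,e_d$, maximality gives $Y\subseteq[-1,1]^d$. Let $\eta:=\eps/n$, and try every point $o$ of the grid $\frac\eta d\Z^d\cap[-1,1]^d$ in these coordinates. Fix $y\in\Gamma^*$. The set $(1-\eta)y+\eta Y_0\subseteq Y$ contains a cube of side $\eta/d$. Hence one of the points tried is $o=y+\eta(y'-y)$ with $y'\in Y$.

Return to Euclidean coordinates, and translate $\Gamma^*$ by $o-y$. If $p\in\Gamma^*\cap D_i$, convexity gives
\[
\dist(p+o-y,D_i)\le\eta\cdot\dist(p+y'-y,D_i)\le\eta\,(f(y')+|p-y|)\le2\eta t .
\]
So detours of total length at most $4n\eta t\le8\eps\OPT$ turn the translate into a tour $\Gamma$ through $o$. This tour stays within distance $5t$ of $o$. Move $o$ to the origin, and scale so that $20t=\Delta$.
\end{proof}

We run our algorithms on every copy and keep the shortest tour. In the analysis, we fix the copy and the tour $\Gamma$ of Lemma~\ref{lem:rescale}. Let $L:=\lceil\log_{3/2}\Delta^2\rceil+1=O(\log\frac n\eps)$, and let $m$ be the least power of two that is at least $L/\eps$.

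\subsection{Overview}\label{sec:overview}

In the plane, we optimize over \emph{plans} (Definition~\ref{def:plan}). A plan is a hierarchical decomposition with guards on its cuts.

\head{Algorithm.}
\begin{compactitem}
\item[1.] Find a shortest graph $F$ that respects some plan (Definition~\ref{def:respect}).
\item[2.] Take an Euler tour of $F$, and add a shortest detour from it to each input disk.
\end{compactitem}

\head{Analysis of Approximation Ratio.}
Lemma~\ref{lem:struct} gives $w(F)\le(1+O(\eps))\OPT$. By Lemma~\ref{lem:sound}, the detours cost $O(nm)=O(\eps\Delta)=O(\eps)\OPT$.

\head{Analysis of Running Time.}
By Lemma~\ref{lem:dp}, Step 1 takes time $\Delta^{O(1)}2^{O(m)}=(n/\eps)^{O(1/\eps)}$. Theorem~\ref{thm:main} therefore follows from these three lemmas.

\subsection{Paper Organization}
\begin{compactitem}
\item[1.] (Section~\ref{sec:cells}.) We construct the guards for one cut, and show how to choose a sparse cut.
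\item[2.] (Section~\ref{sec:ptas}.) We define plans and prove the three lemmas used above.
\item[3.] (Sections~\ref{sec:qptas} and~\ref{sec:hard}.) We prove Theorems~\ref{thm:qptas} and~\ref{thm:hard}.
\end{compactitem}

\section{Adaptive Cells for Disks}\label{sec:cells}

In this section and the next, $d=2$. Let $\sigma$ be an axis-parallel segment of length $s$ with integer endpoints. Divide it into $m$ closed intervals of equal length, called \emph{slots}. Let $S$ be a nonempty compact set such that $\dist(c,S)\le6s$ for all $c\in\sigma$.

\begin{definition}[Adaptive Cells]\label{def:cells}
Starting from $\sigma$, halve an interval $I$ whenever $\dist(I,S)<2|I|$ and $I$ is not a slot. The final intervals are the \emph{cells} of $(\sigma,S)$. A cell is \emph{far} if $\dist(I,S)\ge2|I|$, and \emph{near} otherwise. The pair $(\sigma,S)$ is \emph{$q$-sparse} if it has at most $q$ cells of each length.
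\end{definition}

Every near cell is a slot. A cell $I\ne\sigma$ is half of an interval whose distance to $S$ is less than $4|I|$. Hence every cell $I$ satisfies
\begin{equation}\label{eq:six}
\dist(c,S)\le6|I|\qquad\text{for all }c\in I.
\end{equation}

\subsection{Cell Property}

We begin with an enumerable version of the one-dimensional entropy bound of~\cite{Dud74,Bro76}.

\begin{lemma}[Encoding Concave Functions]\label{lem:concave}
For each integer $K\ge1$, we can list in time $2^{O(K)}$ a family $\mathcal F_K$ of piecewise linear functions on $[0,1]$ with the following property. For every concave $36$-Lipschitz function $\phi$ with $|\phi(0)|\le36$, some $\psi\in\mathcal F_K$ satisfies $\phi-\frac2{K^2}\le\psi\le\phi$.
\end{lemma}
\begin{proof}
For $0\le j\le K$, let $a_j:=\lceil K\phi'(j/K)\rceil$, where we use the right derivative except at $1$. This is a nonincreasing sequence of integers in $[-36K,36K]$, so there are $2^{O(K)}$ possibilities. Split $[\frac jK,\frac{j+1}K]$ into $v_j:=a_j-a_{j+1}+1$ equal pieces. There are at most $73K$ pieces in all.

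On one such piece, with left endpoint $x_0$, the slopes of $\phi$ lie in $[\frac{a_j-v_j}K,\frac{a_j}K]$. Since the piece has length $\frac1{Kv_j}$,
\[
-\tfrac1{K^2}\le\phi(x)-\phi(x_0)-\tfrac{a_j}K(x-x_0)\le0 .
\]
Let $b:=\lfloor K^2\phi(x_0)\rfloor$. Then $\psi(x):=\frac{b-1}{K^2}+\frac{a_j}K(x-x_0)$ satisfies the required bounds on the closed piece. At a shared endpoint, either formula may be used. These bounds leave at most three values of $b$ for the next piece, and the first piece has $O(K^2)$ values. Let $\mathcal F_K$ consist of the functions given by all these choices.
\end{proof}

Given an interval $I$ and $\psi\in\mathcal F_K$, we define
\[
r_{I,\psi}(c):=|I|\cdot\sqrt{\max\{0,\ \psi(x)+x^2\}},
\]
where $x\in[0,1]$ is the relative position of $c$ in $I$.

\begin{lemma}[Spikes for a Far Cell]\label{lem:far}
Let $I$ be a far cell and let $K\ge2$ be an integer. There are $\psi\in\mathcal F_K$ and a finite union $A$ of segments, each starting in $S$ and lying in the convex hull of $S\cup I$, such that the segments have total length $O(|I|/K)$ and
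\[
\dist(c,A)\le r_{I,\psi}(c)\le\dist(c,S)\qquad\text{for all }c\in I .
\]
\end{lemma}
\begin{proof}
Scale so that $I=[0,1]\times\{0\}$. For $c=(x,0)$, let $f(x):=\dist(c,S)\in[2,6]$. Fix a nearest point $p(x)\in S$. Its first coordinate $p_1(x)$ lies in $[-6,7]$. The function
\[
\phi(x):=f(x)^2-x^2=\min_{p\in S}\,(|p|^2-2xp_1)
\]
is concave and $14$-Lipschitz on $[0,1]$, and $0\le\phi(0)\le36$. Take $\psi$ from Lemma~\ref{lem:concave}. Since $f\ge2$, we get $f(x)-\frac1{K^2}\le r_{I,\psi}(c)\le f(x)$.

Divide $[-6,8]$ into $14K$ intervals of length $1/K$, and group the points of $I$ by the interval that contains $x+p_1(x)$. From each nonempty group, choose one point $c'=(x',0)$, and let $p':=p(x')$. Add to $A$ the segment from $p'$ to $p'':=(1-\lambda)p'+\lambda c'$, where $\lambda:=2/K^2$. The total length is at most $14K\cdot6\lambda=168/K$.

Let $c=(x,0)$ be in the group of $c'$. By Fact~\ref{fact:near}, the numbers $x-x'$ and $p_1(x)-p_1(x')$ do not have opposite signs. Their sum has absolute value at most $1/K$, so their product is at most $\frac1{4K^2}$. Fact~\ref{fact:near} now gives $|c-p'|^2\le f(x)^2+\frac1{2K^2}$, and hence $|c-p'|\le f(x)+\frac1{K^2}$. Finally, $|c-c'|\le1$ and $|c-p'|\ge2$ imply
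\[
|c-p''|\le(1-\lambda)|c-p'|+\lambda\le|c-p'|-\lambda\le f(x)-\tfrac1{K^2}\le r_{I,\psi}(c).\qedhere
\]
\end{proof}

\begin{definition}[Profile and Guards]
A \emph{profile} on $\sigma$ consists of a division of $\sigma$ into intervals that are unions of slots, an integer $K_I\ge0$ for each interval $I$ such that $\sum_IK_I\le3m$, and a function $\psi_I\in\mathcal F_{K_I}$ whenever $K_I>0$.

The profile has one \emph{guard} for each integer point $c\in\sigma$. Let $I$ be the first interval that contains $c$. The guard is the disk $B(c,\lceil r_{I,\psi_I}(c)\rceil)$ if $K_I>0$, and $B(c,0)$ otherwise. A guard \emph{certifies} a disk $B(c_0,r)$ if it is contained in $B(c_0,r+2)$.
\end{definition}

There are at most $2^m$ divisions, at most $2^{4m}$ choices of the numbers $K_I$, and $\prod_I2^{O(K_I)}$ choices of the functions. So $\sigma$ has $2^{O(m)}$ profiles, and we can list them without knowing $S$.

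\begin{lemma}[Cell Property]\label{lem:cell}
Suppose $(\sigma,S)$ is $q$-sparse. There are a profile on $\sigma$ and finitely many polygonal paths, called \emph{spikes}, such that the following hold.
\begin{compactitem}
\item[(i)] Each spike starts in $S$ and lies in the convex hull of $S\cup\sigma$. The total length is $O(qs/m)$.
\item[(ii)] Every guard meets a spike.
\item[(iii)] If a disk $B(c,r)$ contains a point $p\in S$ and the segment $cp$ meets $\sigma$, then some guard certifies $B(c,r)$.
\end{compactitem}
\end{lemma}
\begin{proof}
Use the division into cells. For a near cell $I$, let $K_I:=0$, and take a spike that goes from $S$ to an endpoint of $I$ and then along $I$. There are at most $q$ near cells, so these spikes cost $O(qs/m)$.

At most $\min\{2^k,q\}$ cells have length $s/2^k$. Summing over all cells,
\[
\Phi:=\sum_I\sqrt{|I|/s}\ \le\ \sum_{k\ge0}\min\{2^k,q\}\,2^{-k/2}=O(\sqrt q).
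\]
For a far cell $I$, apply Lemma~\ref{lem:far} with $K_I:=1+\lceil\frac m\Phi\sqrt{|I|/s}\,\rceil$. There are at most $m$ cells, so $\sum_IK_I\le3m$. Up to a constant factor, the spikes of the far cells cost
\[
\sum_{I\text{ far}}\frac{|I|}{K_I}\le\frac{s\Phi}m\sum_I\sqrt{|I|/s}=\frac{s\Phi^2}m=O\Big(\frac{qs}m\Big).
\]
This proves (i) and (ii).

For (iii), let $cp$ meet $\sigma$ at $c'$, and let $B(c'',r'')$ be a guard with $|c'-c''|\le\frac12$. Then $r''\le\dist(c'',S)+1\le|c'-p|+\frac32$. Therefore $|c-c''|+r''\le|c-c'|+|c'-p|+2\le r+2$.
\end{proof}

\subsection{Choosing a Sparse Cut}

A \emph{rectangle} will always be closed and axis-parallel, with integer corners, aspect ratio at most $3$, and sides of length at most $\Delta$. Let $a$ be the length of a longer side of $R$. We call $R$ \emph{small} if $a<3m$. Otherwise, a \emph{cut} of $R$ is a segment across $R$, perpendicular to that side, at an integer coordinate in its middle third. A cut has length $s\in[a/3,a]$, and $\Diam(R)\le6s$. It splits $R$ into two rectangles, called its \emph{halves}, each with at most $\frac23$ of the area.

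\begin{lemma}[Sparse Cut]\label{lem:cut}
Let $H$ be a connected geometric graph with $w(H)\ge\Delta/40$. Let $R$ be a rectangle that meets $H$ and is not small, and let $W_R$ be the length of the part of $H$ within distance $7a$ of $R$. Then $R$ has a cut $\sigma$ such that $(\sigma,S)$ is $O(W_R/a)$-sparse for every nonempty compact $S\subseteq H\cap R$.
\end{lemma}
\begin{proof}
Say the cuts are vertical. Project the length measure of that part of $H$ to the horizontal axis, obtaining a measure $\mu$ of mass $W_R>0$. Call an integer $x$ in the middle third \emph{bad} if $\mu([x-t,x+t])>28tW_R/a$ for some $t\ge1$.

Choose one such interval for each bad integer. By the Vitali covering lemma, there is a disjoint subfamily whose threefold dilations cover all bad integers. The half-lengths $t_j$ in this subfamily satisfy $\sum_jt_j<a/28$. So the number of bad integers is at most $\sum_j(6t_j+1)<a/4$. The middle third contains at least $a/3-1\ge a/4$ integers. Hence we can cut at an integer $x$ that is not bad.

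Suppose $(\sigma,S)$ has $N$ cells of length $t$, and note that $1\le s/m\le t\le a$. By~\eqref{eq:six}, the midpoint of each such cell is within $6t$ of a point $p\in H$. Since $H$ is connected, its length in $B(p,t)$ is at least $\min\{t,w(H)\}\ge t/40$. The disks of radius $7t$ around the $N$ midpoints cover each point at most $15$ times. Thus
\[
Nt/40\le15\,\mu([x-7t,x+7t])=O(tW_R/a).\qedhere
\]
\end{proof}

\section{A PTAS for Disks}\label{sec:ptas}

\subsection{Hierarchical Decomposition with Guards}

Let $R_0:=[-\frac\Delta2,\frac\Delta2]^2$. Each rectangle $R$ of the decomposition is responsible for a set $\Pen(R)$ of \emph{pending} disks, all centered in $R$.

\begin{definition}[Plan]\label{def:plan}
A \emph{plan} is a tree of rectangles with root $R_0$, built by the following choices.
\begin{compactitem}
\item[1.] Choose a profile on each side of $R_0$. Their guards must certify every input disk centered outside $R_0$. Hand to $R_0$ all these guards, and all input disks centered in $R_0$.
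\item[2.] For each rectangle $R$ of the tree, $\Pen(R)$ consists of the disks handed to $R$ that have radius less than $\Diam(R)$. If $R$ is small, it is a leaf.
\item[3.] Otherwise, choose a cut $\sigma$ of $R$, choose one or both halves as its children, and choose a profile on $\sigma$ for each child. A disk of $\Pen(R)$ \emph{survives} if no guard of these profiles certifies it. Every half that contains the center of a surviving disk must be a child. Hand to each child the guards of its own profile, and the surviving disks centered in it.
\end{compactitem}
\end{definition}

Since areas shrink by a factor of $\frac23$, a plan has depth less than $L$.

\head{Portals.}
The origin is a portal, denoted by $o$. Each cut has $m$ further portals, one at the first endpoint of each slot. Portals are distinct vertices even when their positions coincide. Let $P(R)$ be the set of portals that lie in $R$ and are either $o$ or portals of the cut of a proper ancestor of $R$.

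\begin{definition}[Respecting a Plan]\label{def:respect}
A geometric graph $F$ \emph{respects} a plan if it is connected, contains $o$, has only even degrees, and is an edge-disjoint union of graphs $F_R$, one for each leaf $R$, where $\emptyset\ne V(F_R)\subseteq P(R)$.
\end{definition}

\begin{lemma}[Near Feasibility]\label{lem:sound}
If $F$ respects a plan, then every input disk is within distance $5m+2L=O(m)$ of $F$.
\end{lemma}
\begin{proof}
The graph $F$ meets every leaf, and hence every rectangle of the plan. We show by induction that a disk $D$ handed to a rectangle $R$ of height $j$ has $\dist(D,F)\le5m+2j$. If $D\notin\Pen(R)$, then $D\supseteq R$, and so $D$ meets $F$. If $R$ is a leaf, the claim follows from $\Diam(R)\le5m$. In the remaining case, either $D$ is handed to a child, or $D$ is certified by a guard $D'$ that is handed to a child. In the latter case $\dist(D,F)\le\dist(D',F)+2$. This completes the induction. Every input disk is handed to $R_0$ or is certified by a disk handed to $R_0$.
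\end{proof}

\subsection{Structural Property}

\begin{lemma}[Structural Property]\label{lem:struct}
There are a plan and a graph $F$ that respects it such that $w(F)\le(1+O(\eps))\,w(\Gamma)$.
\end{lemma}
\begin{proof}
We grow the plan from the root. A rectangle is \emph{current} if it has been created but not cut. We maintain a geometric graph $H$, which is an edge-disjoint union of nonempty graphs $H_R\subseteq R$ over the current rectangles, with these invariants.
\begin{compactitem}
\item[(a)] $H$ is connected, contains $o$, and has only even degrees.
\item[(b)] Each vertex of $H_R$ either is in $P(R)$ or is \emph{private}. A private vertex is not a portal and belongs to no other $H_{R'}$.
\item[(c)] Every disk handed to a current rectangle $R$ meets $H_R$.
\end{compactitem}
To \emph{attach} a spike, we make its starting point a vertex, subdividing an edge if necessary, and add two copies of each of its edges. All new vertices are private. This preserves (a) and (b). No step will decrease $w(H)$, so $w(H)\ge\Delta/40$ throughout.

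\head{The Root.}
Let $H$ be the cycle $\Gamma$, with all vertices private except $o$. Each side $\sigma$ of $R_0$ is at distance at least $\Delta/4$ from $\Gamma$, so $(\sigma,\Gamma)$ has at most $8$ cells. Apply Lemma~\ref{lem:cell} to the four sides and attach the spikes, at cost $O(\Delta/m)=O(w(\Gamma)/m)$. Part (iii) of that lemma gives the requirement in Step 1 of Definition~\ref{def:plan}. Invariant (c) follows from part (ii) and the feasibility of $\Gamma$.

\head{Cutting One Rectangle.}
Let $R$ be current and not small. Take the cut $\sigma$ of Lemma~\ref{lem:cut}, with halves $R_1,R_2$ and sparsity $q=O(W_R/a)$. Subdivide the edges of $H_R$ that cross $\sigma$, and assign each edge to one half that contains it. Let $H_i$ consist of the edges assigned to $R_i$ and all vertices of $H_R$ in $R_i$. Let $S_i$ be the set of points occupied by $H_i$ at this moment. The children of $R$ are the halves with $S_i\ne\emptyset$.

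To restore (b), we patch as in~\cite{Aro98}. Assign each private vertex on $\sigma$ to one slot that contains it. Consider a slot that receives vertices $v_1,\dots,v_t$, where $t\geq1$, listed in order from its portal $v_0$. Split each $v_j$ with $j\ge1$ into one private copy in $H_1$ and one in $H_2$. In each $H_i$, add the path $v_0v_1\cdots v_t$ on these copies. Then, for $j=t,\dots,1$, duplicate its edge $v_{j-1}v_j$ if the copy of $v_j$ has odd degree.

The graph $H$ stays connected. All its vertices other than $v_0$ now have even degree, and hence so does $v_0$. The cost is at most $4s/m$ per slot. Each slot treated is a cell of $(\sigma,S_1)$, so there are at most $q$ of them.

Next, for each child $R_i$, apply Lemma~\ref{lem:cell} to $(\sigma,S_i)$. Use the resulting profile, and attach the spikes to $H_i$ to form $H_{R_i}$. The spikes lie in $R_i$ by convexity, and the new guards meet them.

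Let $D$ be a surviving disk with center $c\in R_i$. By (c), it contains a point $p\in S_1\cup S_2$. If $p$ were in $S_{3-i}$, the segment $cp$ would meet $\sigma$, and $D$ would be certified by Lemma~\ref{lem:cell}(iii). So $p\in S_i$. Thus $R_i$ is a child, as Step 3 requires, and (c) is preserved. The total cost of cutting $R$ is $O(qs/m)=O(W_R/m)$.

\head{Bounding the Cost.}
We cut in rounds $j=0,\dots,L-1$. At the start of round $j$, each current rectangle that is not small has area at most $(\frac23)^j\Delta^2$. The round cuts those whose area exceeds $(\frac23)^{j+1}\Delta^2$. For all of them, we apply Lemma~\ref{lem:cut} to the graph $H$ at the start of the round. This is valid because cutting one rectangle does not change the graph of another.

The rectangles of a round have disjoint interiors, and their side lengths agree up to a constant factor. So each point of the plane is counted in $O(1)$ of the quantities $W_R$, and $\sum_RW_R=O(w(H))$. Each round therefore multiplies $w(H)$ by $1+O(1/m)$. At the end,
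\[
w(H)\le(1+O(1/m))^{L+1}\,w(\Gamma)\le(1+O(\eps))\,w(\Gamma).
\]

\head{Removing Private Vertices.}
All current rectangles are now leaves. By (a) and (b), each $H_R$ contains a portal. Follow an Euler tour of $H$ from $o$. Between two consecutive visits to portals, it stays in a single $H_R$. Replace this part by one edge and assign the edge to $F_R$, discarding loops. Let $V(F_R)$ be the set of portals in $H_R$. The resulting graph $F$ respects the plan, and $w(F)\le w(H)$.
\end{proof}

\subsection{Dynamic Program}

The \emph{entry} of a rectangle is the triple $(R,P(R),\Pen(R))$. It determines which choices are allowed at $R$. Together with such a choice, it determines the entries of the children.

\begin{lemma}[Number of Entries]\label{lem:count}
At most $\Delta^{O(1)}2^{O(m)}$ entries can be reached from the root by allowed choices. Each has $|P(R)|=O(m)$.
\end{lemma}
\begin{proof}
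Call the cut of a proper ancestor \emph{nearby} if it is within distance $\Diam(R)+2$ of $R$. Consider the vertical cuts of ancestors that lie to the left of $R$, at coordinates $x_1<x_2<\cdots$. The rectangle cut at $x_{j+1}$ contains $R$ and has its left side at $x_j$. Hence $x_{j+1}-x_j$ is at least one third of the width of $R$, which is $\Omega(\Diam(R)+2)$. The other three directions are symmetric. So there are $O(1)$ nearby cuts. They determine $P(R)$, and $|P(R)|=O(m)$.

By Definition~\ref{def:plan}, a disk is in $\Pen(R)$ exactly when all of the following hold.
\begin{compactitem}
\item Its center is in $R$, and its radius is less than $\Diam(R)$.
\item It is an input disk, a guard on a side of $R_0$, or a guard on the cut of a proper ancestor that belongs to the half containing $R$.
\item After it is introduced, no guard on a later cut of a proper ancestor of $R$ certifies it.
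\end{compactitem}
A guard that certifies such a disk is centered within distance $\Diam(R)+2$ of $R$. So only nearby cuts matter in the last two conditions. The entry is therefore determined by $R$, the four profiles of the root, and the ordered list of nearby cuts with their profiles. These data have $\Delta^{O(1)}2^{O(m)}$ possible values.
\end{proof}

\begin{lemma}[Running Time]\label{lem:dp}
A shortest graph that respects some plan, if there is one, can be found in time $\Delta^{O(1)}2^{O(m)}$.
\end{lemma}
\begin{proof}
A \emph{partial solution} for an entry of $R$ consists of allowed choices at and below $R$, and a graph $F_{R'}$ with $\emptyset\ne V(F_{R'})\subseteq P(R')$ for each resulting leaf $R'$. In the union of these graphs, every component must contain a vertex of $P(R)$, and every vertex outside $P(R)$ must have even degree. Let $U\subseteq P(R)$ be the set of portals of $P(R)$ that are used, let $T\subseteq U$ be those of odd degree, and let $\pi$ be the partition of $U$ into components.

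Since $P(R_0)=\{o\}$, the partial solutions at the root are exactly the plans with graphs that respect them. In any of these, the part below $R$ is a partial solution, and it shares only vertices of $U$ with the rest.

\head{Pruning.}
For each entry and each pair $(U,T)$, we prune a family of partial solutions to size $2^{|U|}$ by Fact~\ref{fact:rank}. To see that this is safe, suppose an optimal solution uses a member of the family. Let $\pi^\circ$ be the partition of $U$ induced by the rest of that solution. By connectivity, every component of the rest meets $U$, and $\pi$ and $\pi^\circ$ have join $\{U\}$. Substitute the retained member given by Fact~\ref{fact:rank}, with its choices below $R$. The result is still a plan, because the entry is unchanged. The graph is connected, contains $o$, has even degrees, and is no longer than before.

\head{Evaluating the Entries.}
At a leaf, start from the edgeless graph on each nonempty $U\subseteq P(R)$. Go through the pairs in $U$, add zero, one or two copies of the corresponding edge, and prune after each pair. More copies are never needed, and the same substitution shows that this pruning is safe.

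At any other entry, try all $\Delta\cdot2^{O(m)}$ choices. For each allowed choice, combine the retained solutions of the children in all ways, and keep the combinations that are partial solutions. Then prune. By induction from the leaves, some optimal solution is retained at the root. Each entry retains $2^{O(m)}$ solutions and has $n+O(L\Delta)$ pending disks. With memoization, Lemma~\ref{lem:count} gives the time bound.
\end{proof}

As explained in Section~\ref{sec:overview}, this completes the proof of Theorem~\ref{thm:main}.

\section{A QPTAS for Balls}\label{sec:qptas}

Lemma~\ref{lem:far} uses the fact that a cut is one-dimensional. In higher dimensions we place the cells on the tour, and we adapt their sizes to how much of the tour runs close to each ball. Let $h$ be the least power of two that is at least $L^2/\eps$. Put $\theta:=h^{-2}$, $J:=2d+1$ and $W:=w(\Gamma)$.

\begin{lemma}[Adaptive Cells for Balls]\label{lem:balls}
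Let $0<s\le\Delta$, and consider at most $n$ balls of radius $s$ that meet $\Gamma$. There is a family of balls centered on $\Gamma$, called cells, such that each given ball meets a cell. The radii of the cells lie in $[\theta^Js,s]$ and sum to $O(\frac{W\log n}h)$.
\end{lemma}
\begin{proof}
For $0\le j\le J$, let $\rho_j:=\theta^js$. Choose a set $X_j\subseteq\Gamma$ of $O(W/\rho_j)$ points such that every point of $\Gamma$ is within $\rho_j$ of $X_j$. For $j\ge1$, call a ball \emph{$j$-heavy} if at least $h$ points of $X_j$ are within $4\rho_j$ of it. The greedy hitting set algorithm finds $O(\frac{|X_j|\log n}h)$ points of $X_j$ such that each $j$-heavy ball is within $4\rho_j$ of one of them. Place cells of radius $4\rho_j$ at these points. Their radii sum to $O(\frac{W\log n}h)$.

It remains to treat the balls that are not heavy for any $j$. Their centers are within $2s$ of $X_0$. Divide them into $O(\theta^{-d}W/s)$ classes, so that the centers in a class have diameter at most $\theta s$. The \emph{contact} of a ball is a fixed point of $\Gamma$ nearest to its center. The contacts of a class have diameter at most $3\rho_0$.

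Suppose the contacts of a subfamily of a class have diameter at most $3\rho_{j-1}$. Fix a ball $D=B(c,s)$ in it. By Fact~\ref{fact:near}, each contact $p'$ of the subfamily satisfies
\[
|c-p'|^2\le s^2+2\cdot\theta s\cdot3\rho_{j-1}\le(s+3\rho_j)^2 .
\]
So the point of $X_j$ nearest to $p'$ is within $4\rho_j$ of $D$. Split the subfamily according to this point. Since $D$ is not $j$-heavy, there are fewer than $h$ parts. The contacts of each part lie within $\rho_j$ of one point of $X_j$.

Repeating this for $j=1,\dots,J$ covers the contacts of a class by $h^J$ cells of radius $\rho_J$. Over all classes, these radii sum to $O(\theta^{-d}W/s)\cdot h^J\theta^Js=O(Wh^{2d-J})=O(W/h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qptas}]
Let $d'$ be the power of two in $[d,2d)$, and let $\delta:=\theta^J/d'$. Increase every radius to at least $1/\delta$. At the end, detours of total length $O(n/\delta)=O(\eps\Delta)$ undo this change. The \emph{scale} $s(D)$ of a ball of radius $r$ is the largest power of two that is at most $\min\{r,\Delta\}$. There are at most $L$ scales, and $\delta s(D)$ is an integer.

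\head{Moving to Lattice Points.}
Inside each $D$, choose a ball of radius $s(D)$ that meets $\Gamma$. Apply Lemma~\ref{lem:balls} at each scale $s$. For a cell $B(x,\rho)$, let $\rho'\ge\delta s$ be the largest power of two that is at most $\rho/d$. Add detours from $x$ to the $O(1)$ points of $\rho'\Z^d\cap B(x,3\rho)$. A ball of radius $s$ that meets the cell contains a ball of radius $\rho$ inside $B(x,3\rho)$, and so it contains one of these points.

The detours cost $O(LW\log n/h)=O(\eps W)$. After shortcutting, we have a tour $\Gamma'$ of length $(1+O(\eps))W$ whose vertices are points $x_D\in D\cap\delta s(D)\Z^d$, all in $[-4\Delta,4\Delta]^d$.

\head{A Graph of Small Treewidth.}
We use a lattice version of Talwar's embedding~\cite{Tal04}. Choose $v$ uniformly from $\{0,\dots,16\Delta-1\}^d$. Build the quadtree of half-open cubes from the root $v+[-24\Delta,8\Delta)^d$ down to side $1$. For a cube $Q$ of side $t$, let $V(Q):=Q\cap\max\{1,\delta t/h\}\Z^d$. For $t\ge2$, the \emph{bag} of $Q$ is the union of $V(Q')$ over its children $Q'$, and it contains $V(Q)$. Let $G$ join every two points in a common bag by an edge of Euclidean length. The bags form a tree decomposition of $G$ of width $b=O(h/\delta)^d$.

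Let $x\ne y$ be integer points whose smallest common cube has side $t$. From each of them, climb the quadtree through the nearest points of the sets $V(Q)$. This gives $\dist_G(x,y)\le|x-y|+O(\delta t/h)$. A given value of $t$ occurs with probability $O(|x-y|/t)$. Hence
\begin{equation}\label{eq:stretch}
\mathbf E\big[\dist_G(x,y)-|x-y|\big]=O(L/h)\cdot|x-y| .
\end{equation}

\head{Assigning Each Ball to One Bag.}
If $s(D)=\Delta$, let $Q_D$ be the root. Otherwise let $s:=s(D)$, and let the \emph{anchor} $a_D$ be a point of $(s/d')\Z^d$ nearest to the center of $D$. Then $a_D\in D\subseteq B(a_D,3s)$. Let $Q_D$ be the cube of side $\min\{hs,32\Delta\}$ that contains $a_D$. We have $a_D\in V(Q_D)$. For every ball, $x_D\in V(Q_D)$ whenever $x_D\in Q_D$.

Call an anchor of scale $s$ \emph{bad} if some integer point of $B(a_D,3s)$ is outside $Q_D$. This has probability $O(1/h)$. There are $O(W/s)$ distinct anchors of scale $s$, because they are within $3s$ of $\Gamma$. For each one, fix a segment of length at most $3s$ to a vertex of $\Gamma'$, independently of $v$. Over all scales, these segments have length $O(LW)$.

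Add to $\Gamma'$ two copies of the segment of each bad anchor, and replace every edge by a shortest path in $G$. The resulting closed walk visits $D\cap V(Q_D)$ for every $D$. We bound its stretch by applying~\eqref{eq:stretch} to the edges of $\Gamma'$ and to all the fixed segments, bad or not. The expected length is at most
\[
(1+O(\eps))W+O(LW/h)+O(L/h)\cdot O(LW)=(1+O(\eps))W .
\]

\head{Algorithm.}
For every shift $v$, we find a shortest closed walk in $G$ that visits all the sets $D\cap V(Q_D)$. The standard dynamic program for connected Eulerian multigraphs records, at each bag, the vertices used, their degree parities, and their partition into components. Each set $D\cap V(Q_D)$ lies in one bag, where we discard the states that use none of its vertices. The total time is $b^{O(b)}\Delta^{O(1)}$, and $b=(\frac{\log n}\eps)^{O(d^2)}$.
\end{proof}

\section{Hardness for Balls}\label{sec:hard}

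There is a constant $\eps_1>0$ such that it is \textbf{NP}-hard to estimate the vertex cover number $\vc(G)$ of a cubic graph $G$ within a factor $1+\eps_1$~\cite{CC06}. We build an almost straight path on which spikes stand for vertices and balls stand for edges. The spikes are much shorter than the path, but they are much longer than the excess of the path over a straight segment. Repeating the construction at many scales makes them dominate the cost. The path is derived from a helix of the kind used by Assouad~\cite{Ass83}. The fact that excess length is quadratic in slope also underlies Jones's traveling salesman theorem~\cite{Jon90}.

\head{Notations and Parameters.}
The notation of this section is independent of the previous ones. Fix an integer $k\ge2$ and a small constant $\eta>0$. Hidden constants may depend on both. Let $G$ have $N$ vertices, where $N$ is large. Let $\lambda$ be the least even integer with $\lambda^k\ge64N$, and put $M:=\lambda^k=\Theta(N)$ and $\beta:=\lambda^{-2}$. A \emph{sample} is a multiple of $1/M$ in $[-\frac12,\frac12]$.

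Color $G$ greedily with colors $0,1,2,3$. Give the vertices distinct positions $x_v$ that are multiples of $2/M$, placing color $j$ in $[-\frac14+\frac j8,-\frac3{16}+\frac j8]$. For an edge $e=uv$, let $\delta_e(x):=\min\{|x-x_u|,|x-x_v|\}$. This function is linear between consecutive multiples of $1/M$. Define
\[
\xi(x):=\big(1,\ (\lambda^{-j}\cos2\pi\lambda^jx,\ \lambda^{-j}\sin2\pi\lambda^jx)_{0\le j<k}\big),\qquad\Xi(x):=\xi(x)\otimes\xi(x).
\]
The map $\Xi$ has period $1$ and is $O(1)$-Lipschitz. Its norm is $O(1)$ and does not depend on $x$.

\begin{lemma}[Exposing Two Points]\label{lem:expose}
For each edge $e=uv$, there is a vector $a_e$ of norm $\eta$ such that $\ip{\Xi(x)}{a_e}$ vanishes at $x_u$ and $x_v$, is $\Omega(\delta_e(x)/\lambda)$ at every sample $x$, and is $\Omega(1)$ at every sample with $|x|\ge\frac38$.
\end{lemma}
\begin{proof}
We can write $\psi_v(x):=\sum_{j<k}\lambda^{-j}(1-\cos2\pi\lambda^j(x-x_v))$ as $\ip{\xi(x)}{b_v}$ with $|b_v|=\Theta(1)$. Let $a_e$ be $b_u\otimes b_v$ scaled to norm $\eta$. Then $\ip{\Xi}{a_e}=\Theta(1)\cdot\psi_u\psi_v$.

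For a sample $x$, let $t_v$ be the distance from $x-x_v$ to $\Z$. Since $|x-x_v|\le\frac34$, we have $t_v\ge|x-x_v|/3$. We use the inequality $1-\cos2\pi t\ge8t^2$ for $t\in[0,\frac12]$. The term $j=0$ gives $\psi_v(x)\ge8t_v^2$. If $t_v>0$, then $t_v\ge\lambda^{-k}$. In that case, the largest $j<k$ with $\lambda^jt_v\le\frac12$ has $\lambda^jt_v\ge\frac1{2\lambda}$, and its term gives $\psi_v(x)\ge4t_v/\lambda$.

By the coloring, one of $t_u,t_v$ is at least $\frac1{32}$. Apply the first bound to that vertex and the second bound to the other. If $|x|\ge\frac38$, then both $t_u$ and $t_v$ are at least $\frac18$, and we apply the first bound twice.
\end{proof}

\head{The Pattern.}
Let $d:=(2k+1)^2+2$, and write points of $\R^d$ as $X=(x,y,z)$ with $x,z\in\R$. Let $\mathbf e$ be the first unit vector. For $|x|\le\frac12$, let $X(x):=(x,\beta\Xi(x),\zeta(x))$, where $\zeta(x)$ is the smaller value that puts this point on the sphere $z=\beta|X|^2$. The function $\zeta$ is even, and both $\zeta$ and $\zeta'$ are $O(\beta)$. In particular, $X(\frac12)=X(-\frac12)+\mathbf e$. We call the line through these two points the \emph{axis}.

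Let $T$ be an integer to be chosen below. The polygonal path $\Pi$ has one vertex for each multiple of $1/M$ in $[-T-\frac12,2T-\frac12]$, with that number as its first coordinate. In the middle third, the vertices are $X(x)+i\mathbf e$ for samples $x$ and integers $0\le i<T$. The other vertices lie on the axis. Every edge of $\Pi$ has slope $O(\beta)$ and length at most $2/M$.

Let $C_e:=\frac1{2\beta}(0,-a_e,1)$ and $r:=|C_e|=\frac{\sqrt{1+\eta^2}}{2\beta}$. Then
\begin{equation}\label{eq:power}
\beta\,(|X-C_e|^2-r^2)=\beta|X|^2-z+\ip y{a_e}.
\end{equation}
The \emph{pattern} consists of $\Pi$ and the balls $D_{e,i}:=B(C_e+i\mathbf e,\ r-h)$, for all edges $e$ and $0\le i<T$, where $h$ is given by the next lemma.

\begin{lemma}[Distances in the Pattern]\label{lem:pattern}
There is $h=\Theta(\frac\beta{\lambda M})$, independent of $T$, such that the following hold.
\begin{compactitem}
\item[(i)] Every point $X=(x,y,z)$ of $\Pi$ satisfies $\dist(X,D_{e,i})\ge(1-\eta)h+4Mh\,\delta_e(x-i)$.
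\item[(ii)] The segment of length $(1+\eta)h$ from $X(x_v)+i\mathbf e$ in the positive $z$-direction meets $D_{e,i}$ for every edge $e$ at $v$.
\end{compactitem}
\end{lemma}
\begin{proof}
Translate so that $i=0$. A vertex $X$ of $\Pi$ agrees with $X(x')$, for some sample $x'$, except in its first coordinate $x$. We have $x'=x$ if $|x|\le\frac12$. At $X$, the right side of~\eqref{eq:power} equals
\[
\beta\big(\ip{\Xi(x')}{a_e}+x^2-x'^2\big).
\]
For $|x|\le\frac12$, this is $\Omega(\beta\delta_e(x)/\lambda)$ by Lemma~\ref{lem:expose}. For $|x|>\frac12$, it is $\Omega(\beta x^2)$, because either $|x'|<\frac38$ or $\ip{\Xi(x')}{a_e}=\Omega(1)$. Divide by $\beta(|X-C_e|+r)=O(1+|x|)$. We obtain a constant $c>0$ such that every vertex of $\Pi$ satisfies
\[
|X-C_e|-r\ge c\beta\,\delta_e(x)/\lambda .
\]
Let $h:=\frac{c\beta}{4\lambda M}$. Along an edge of $\Pi$, the function $\delta_e$ is linear, and $|X-C_e|$ has second derivative $O(\beta)$ with respect to arc length. So the same inequality holds on the whole edge with an error of $O(\beta/M^2)$. Since $k\ge2$, this error is at most $\eta h$ for large $N$. This proves (i).

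By~\eqref{eq:power}, $X(x_v)$ is at distance exactly $r$ from $C_e$. The unit vector from $X(x_v)$ toward $C_e$ has $z$-coordinate $(1-o(1))/\sqrt{1+\eta^2}$. Since $h=o(r)$, the segment in (ii) reduces the distance to $C_e$ by $(1-o(1))\frac{1+\eta}{\sqrt{1+\eta^2}}\,h\ge h$.
\end{proof}

\head{Moats.}
Let $\tau:=\eta hM=\Theta(\lambda^{-3})$. The \emph{spindle} of a segment is the closed double cone around it whose radius is $\tau t$ at distance $t$ from the nearer endpoint. The spindle of an edge of $\Pi$ is within $\eta h$ of that edge. It has the same range of first coordinates as the edge, because $\tau$ and the slopes are small. So these spindles have disjoint interiors.

Let $Z$ be the spindle of the segment between the ends of $\Pi$. All the balls have radius $O(1/\beta)$ and are centered within $O(1/\beta)$ of the middle third of this segment. Choose $T=\Theta(\frac1{\tau\beta})=\Theta(\lambda^5)$ large enough that $Z$ contains all the edge spindles, and contains each ball at distance at least $2r+1$ from its boundary. The \emph{moat} is the interior of $Z$ minus the edge spindles. It is open, and by Lemma~\ref{lem:pattern}(i) it contains all the balls.

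\begin{lemma}[Cost of a Moat]\label{lem:moat}
A closed curve that meets every $D_{e,i}$ and is not contained in the moat has length at least $2(1-2\eta)hT\cdot\vc(G)$ inside the moat.
\end{lemma}
\begin{proof}
The part of the curve in the moat consists of arcs with both ends on the boundary of the moat. Consider an arc of length $\ell$ that meets a ball. We choose at most $\frac\ell{2(1-2\eta)h}$ pairs $(v,i)$, such that every ball $D_{e,i}$ met by the arc has a chosen pair $(v,i)$ with $v\in e$. Over all arcs, the chosen pairs form vertex covers of $T$ copies of $G$, which proves the lemma.

Suppose an end of the arc is on the boundary of $Z$. Then $\ell\ge2r+1$, and the arc meets balls with at most $\ell+2r+1\le2\ell$ values of $i$. Choose all $N$ vertices for each of these values. This gives at most $2N\ell\le\frac\ell{2h}$ pairs.

Otherwise, both ends are within $\eta h$ of $\Pi$. Lemma~\ref{lem:pattern}(i) then gives $\ell\ge2(1-2\eta)h$. Let $x$ be the first coordinate of a point of $\Pi$ within $\eta h$ of one end. By the same lemma, every ball $D_{e,i}$ met by the arc has $\delta_e(x-i)\le\frac\ell{4Mh}$. Choose all pairs with $|x_v+i-x|\le\frac\ell{4Mh}$. The numbers $x_v+i$ are at least $2/M$ apart, so there are at most $1+\lfloor\frac\ell{4h}\rfloor$ pairs. This number is $1$ if $\ell<4h$, and is at most $\frac\ell{2h}$ otherwise.
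\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Start from the segment between the ends of $\Pi$, and perform $\lambda^4$ rounds. In each round, replace every segment by a similar copy of $\Pi$ with the same ends, and add the corresponding copies of the balls to the instance. Each round multiplies the length of the path by the same factor $\kappa\in[1,1+O(\beta^2)]$. Since $\beta^2=\lambda^{-4}$, the final path has length $O(T)$. The scale factors of all copies of the pattern sum to $\Lambda:=\sum_{j<\lambda^4}\kappa^j\ge\lambda^4$.

The spindles are nested, so the moats of different copies are disjoint. In particular, no tour lies in a single moat. Lemma~\ref{lem:moat} gives
\[
\OPT\ge2(1-2\eta)\,hT\Lambda\cdot\vc(G).
\]
Conversely, the final path passes through the vertices of every copy of $\Pi$. Traverse it twice. In every copy and for every $i$, add the doubled segments of Lemma~\ref{lem:pattern}(ii) at a minimum vertex cover. This gives
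\[
\OPT\le O(T)+2(1+\eta)\,hT\Lambda\cdot\vc(G).
\]
Since $\vc(G)\ge N/2$, we have $h\Lambda\cdot\vc(G)=\Omega(\lambda)$, so the term $O(T)$ is negligible. Hence, for large $N$, the value $\OPT/(2hT\Lambda)$ is within a factor $1\pm2\eta$ of $\vc(G)$.

The instance has $n=(TM)^{O(\lambda^4)}=2^{O(N^{4/k}\log N)}$ balls. Changing each center and radius by at most $\gamma$ changes $\OPT$ by $O(n\gamma)$. So it suffices to compute them to $N^{O(1)}$ bits, which takes time $nN^{O(1)}$.

Choose $\eta$ and $\eps_0$ small in terms of $\eps_1$ only. A polynomial-time $(1+\eps_0)$-approximation in dimension $(2k+1)^2+2$ then estimates $\vc(G)$ within a factor $1+\eps_1$ in time $2^{O(N^{4/k}\log N)}$. If such an algorithm exists for every $k$, then every language in \textbf{NP} is in $\mathbf{DTIME}(2^{n^\delta})$ for every $\delta>0$.
\end{proof}

\end{document}
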